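\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\ii{{\rm i}}
\def\dd{{\rm d}}
\def\dr{{\rm dr}}
\def\eps{\varepsilon}
\def\vp{\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Arg}{Arg}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Surface tension of the stochastic six-vertex model]{The surface tension of the stochastic six-vertex model and large deviations in half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponential asymptotics of the transition probabilities of the stochastic six-vertex model in half-space, from the empty state to an arbitrary macroscopic configuration. They obey a variational principle whose integrand is the surface tension of the ferroelectric six-vertex model. Our main result is an explicit formula for this function at every slope. Equivalently, we compute the free energy of the ferroelectric model in arbitrary electric fields.

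Earlier derivations of this free energy assume that the complex Bethe roots condense on a curve. We avoid the assumption by proving that a circle separates the Bethe roots of the Perron--Frobenius eigenvector from the dual roots. We conclude by computing the extensive part of the current generating function of the asymmetric simple exclusion process on a ring.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

The stochastic six-vertex model in half-space is a Markov process of lattice paths which are created and absorbed along a wall. Garbali, de Gier, Mead and Wheeler \cite{GdGMW} showed that its transition probabilities $G_\nu$ from the empty state form a family of symmetric rational functions, and wrote them as contour integrals of a Pfaffian. Further exact formulas for the associated exclusion processes appear in \cite{dGMRW,GGdGMW}. Asymptotic work in half-space has concentrated on fluctuations about the typical behaviour; see \cite{BBCW,He,DZ}.

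Here we ask how large $G_\nu$ is when the number of steps $L$ is large and $\nu$ is an arbitrary macroscopic configuration. By analogy with dimers \cite{CKP}, one expects $L^{-2}\log G_\nu$ to converge to the value of a variational problem, whose integrand is the \emph{surface tension} of the six-vertex model. The difficulty is to compute this function.

The surface tension is the Legendre transform of the free energy in horizontal and vertical electric fields. A Bethe ansatz solution was announced by Sutherland, Yang and Yang in 1967 \cite{SYY}. It was developed by Nolden \cite{Nolden}, Bukman and Shore \cite{BS}, and Noh and Kim \cite{NK}, and it underlies the variational description of limit shapes in \cite{ZJ,PR}. A horizontal field makes the Bethe roots complex, and these derivations assume that the roots of the leading eigenvector condense on a curve.

The closest rigorous results known to us are the following. For anisotropy $\Delta<1$ and no horizontal field the roots are real, and the free energy is established in \cite{Koz,DKKMT}. De Gier, Kenyon and Watson \cite{dGKW} solved the five-vertex degeneration, where the roots lie on explicit curves. The stochastic model has $\Delta>1$. There, Aggarwal \cite{Agg} showed that a lens-shaped set of slopes carries no pure state, and Das, Liao and Mucciconi \cite{DLM} found the large deviations at speed $L^2$ of the height at one point of the quadrant. For the totally asymmetric exclusion process, Olla and Tsai \cite{OT} gave non-matching bounds at this speed for the whole height function. To our knowledge, the surface tension for $\Delta>1$ has not previously been derived rigorously outside the lens.

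We now describe our results.

\subsection{Six-vertex model and its surface tension}

Fix $q,z\in(0,1)$ and put
\[
b=b(z)=\frac{1-z}{1-qz}.
\]
Paths travel up and to the right on the square lattice, with at most one path per edge. Empty and doubly occupied vertices have weight $1$. The remaining weights are those of \cite{GdGMW}:
\begin{equation}\label{weights}
\begin{array}{c|cc}
 & \text{leaves upwards} & \text{leaves to the right}\\ \hline
\text{enters from below} & qb & 1-qb\\
\text{enters from the left} & 1-b & b
\end{array}
\end{equation}
Every six-vertex model with $\Delta>1$ is equivalent to one of these, up to a reflection and the addition of an affine function to the surface tension.

A configuration is encoded by a \emph{height function} on the faces, which increases by one when a path is crossed upwards or to the left. The \emph{slope} of a function $H(u_1,u_2)$ is $\nabla H:=(-\partial_1H,\partial_2H)$. A slope $(s,t)\in[0,1]^2$ records the densities of occupied vertical and horizontal edges.

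Let $Z_n(p;\eta)$ be the total weight of the configurations on an $n\times n$ box whose height function lies within $\eta n$ of an affine function of slope $p$. The surface tension is
\begin{equation}\label{sigma-def}
\sigma(p)=\sigma_z(p)=-\lim_{\eta\to0}\limsup_{n\to\infty}n^{-2}\log Z_n(p;\eta).
\end{equation}

\subsection{An explicit formula for the surface tension}

Introduce the kernel
\[
X(\vp)=2\sum_{n\ge1}\frac{q^n}{1-q^n}\cos n\vp .
\]
Given $\theta\in(0,\pi)$ and functions $S,T$ on $[-\theta,\theta]$, define the \emph{dressed function} $S^\dr$ and a symmetric bilinear form by
\begin{equation}\label{dress}
S^\dr(\vp)+\int_{-\theta}^{\theta}X(\vp-\psi)S^\dr(\psi)\frac{\dd\psi}{2\pi}=S(\vp),
\qquad
\br{S,T}=\int_{-\theta}^\theta S^\dr T\,\frac{\dd\vp}{2\pi}.
\end{equation}
The equation has a unique solution, because $X$ has non-negative Fourier coefficients. For $r>0$ write $w=re^{\ii\vp}$ and $m=w/(1+w)$, and define two real functions
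\[
R(r,\theta)=\frac{\br{m,1}}{\br{1,1}},\qquad \Gamma(r,\theta)=\br{\im m,\vp}.
\]
Finally, let $J(s)=s/(s+z(1-s))$ and $\mathcal L=\{(s,t):0<s<1,\ J(s)<t<1\}$.

\begin{thm}[proved in Section \ref{sec:sigma}]\label{thm:sigma}
The function $\sigma$ is convex and continuous on $[0,1]^2$, and is determined as follows.
\begin{enumerate}
\item[(i)] The map $(r,\theta)\mapsto(s,t)=(R(r,\theta),R(r/z,\theta))$ is a homeomorphism from $(0,\infty)\times(0,\pi)$ onto $\mathcal L$, and
\begin{equation}\label{sigma-formula}
\sigma(s,t)=\big\langle m-s,\ \log(z+w)-t\log w\big\rangle .
\end{equation}
On $\mathcal L$ the function $\sigma$ is strictly convex and continuously differentiable, with
\[
\partial_s\sigma=-\Gamma(r/z,\theta),\qquad \partial_t\sigma=\Gamma(r,\theta).
\]
\item[(ii)] $\sigma(s,t)=0$ for $s\le t\le J(s)$.
\item[(iii)] $\sigma(s,t)=\sigma(t,s)-(s-t)\log q$ for $t\le s$.
\end{enumerate}
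\end{thm}

Logarithms take their principal values. The physics papers cited above describe the same quantity by an integral equation along the curve of Bethe roots; our contribution is the proof.

\subsection{Large deviations in half-space}\label{intro:half}

Consider the vertices $(i,j)$ with $1\le j\le L$ and $i\ge j$. Those with $i=j$ are boundary vertices. Each has one incoming and one outgoing edge, and may create or absorb a path. We give them the stochastic boundary weights of \cite{GdGMW}, and assume only that all four of these are positive.

Fix $0<x\le y<1/x$ with $x<1$. Bulk vertices have parameter $z=x^2$ if $i\le L$, and $z=xy$ if $i>L$. No path enters from below. By \cite[Section 3.5]{GdGMW}, the probability that the paths leave the top row in the columns $L+\nu_1,L+\nu_2,\dots$ is
\[
G_\nu=G_\nu(\underbrace{x,\dots,x}_{L}\,|\,y,y,\dots).
\]
Fix $M\ge0$ and let $\mathcal D=\{0\le u_2\le1,\ u_2\le u_1\le1+M\}$. Let $\mathcal H$ be the set of Lipschitz functions on $\mathcal D$ which have slope in $[0,1]^2$ and vanish on the bottom side, with the uniform topology. For $H\in\mathcal H$ put
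\[
\mathcal I(H)=\int_{\mathcal D\cap\{u_1<1\}}\sigma_{x^2}(\nabla H)+\int_{\mathcal D\cap\{u_1>1\}}\sigma_{xy}(\nabla H).
\]

\begin{thm}[proved in Section \ref{sec:half}]\label{thm:half}
As $L\to\infty$, the rescaled height function on $\mathcal D$ satisfies a large deviation principle with speed $L^2$ and rate function $\mathcal I$.

Suppose moreover that $\nu=\nu(L)$ has at most $L$ parts, all at most $ML$, and that $L^{-1}\#\{i:\nu_i>uL\}\to F(u)$ for $u\in[0,M]$. Then
\[
\lim_{L\to\infty}L^{-2}\log G_\nu=-\min\big\{\mathcal I(H):H\in\mathcal H,\ H(1+u,1)=F(u)\text{ for }u\in[0,M]\big\}.
\]
\end{thm}

The rate function is explicit by Theorem \ref{thm:sigma}, and it does not depend on the boundary weights. The variational argument follows the pattern of \cite{CKP,Shef}. We give it in full because the ferroelectric weights lack the usual attractiveness property.

\subsection{Separation of the Bethe roots}

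Let $T(z)$ be the row transfer matrix for $k$ paths on a ring of $N$ columns, with an extra factor $e^\gamma$ for each occupied horizontal edge. Let $\Lambda(z)$ be its largest eigenvalue.

\begin{thm}[proved in Section \ref{sec:free}]\label{thm:free}
For $\rho\in(0,1)$ and $\gamma>0$ there is a unique $(r,\theta)\in(0,\infty)\times(0,\pi)$ with $R(r,\theta)=\rho$ and $\Gamma(r,\theta)=\gamma$. As $N\to\infty$ with $k/N\to\rho$,
\[
N^{-1}\log\Lambda(z)\longrightarrow-\br{m-\rho,\log(z+w)}.
\]
\end{thm}

The proof starts from the quantum Wronskian relation \cite{PS}, in the form used by Prolhac \cite{Pro} for the exclusion process. This relation couples the polynomial $Q$ of Bethe roots to a dual polynomial $P$. If a circle separates the zeros of $Q$ from those of $P$, it becomes a nonlinear integral equation on that circle, of the kind introduced in \cite{KBP,DdV}.

The new step is Theorem \ref{thm:sep}, which shows that such a circle exists for all $\gamma>0$ once $N$ is large. Although the roots are complex, the kernel on a circle is real. The real part of the equation then almost closes on itself, and it preserves monotonicity. This prevents a zero of $Q$ and a zero of $P$ from reaching the same circle. As in \cite{YY,DKKMT}, the Perron--Frobenius eigenvalue is tracked by analytic continuation from a point where it is known.

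\subsection{Reduction to the ASEP}

Consider the asymmetric simple exclusion process (ASEP) with $k$ particles on a ring of $N$ sites, jumping right at rate $1$ and left at rate $q$. Let $Y_\tau$ be their total displacement up to time $\tau$, and let $E_N(\gamma)=\lim_{\tau\to\infty}\tau^{-1}\log\mathbb E\,e^{\gamma Y_\tau}$.

\begin{thm}[proved in Section \ref{sec:asep}]\label{thm:asep}
In the setting of Theorem \ref{thm:free},
\[
N^{-1}E_N(\gamma)\longrightarrow-(1-q)\br{m-\rho,m-\rho}.
\]
\end{thm}

The case $q=0$ goes back to Derrida and Lebowitz \cite{DL}.

\subsection{Future prospects}

Two natural problems are not settled here.
\begin{itemize}
\item Our argument needs $\Delta>1$. It does not cover the triangular partition function of \cite{GdGMW} at the point which counts diagonally symmetric alternating-sign matrices. For $|q|=1$ the circle is replaced by a ray, and a second contour appears to be necessary.
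\item Theorem \ref{thm:asep} should give the rate function for the whole height function of the ASEP, in the problem of \cite{OT}. This requires a version of Section \ref{sec:var} in which the slopes are unbounded.
\end{itemize}

\section{Height functions and the variational principle}\label{sec:var}

Throughout, $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Height functions}

Label the faces by $\mathbb Z^2$. On the domains that we use, an integer-valued function $h$ is a height function exactly when
\begin{equation}\label{lip}
h(u)-h(v)\le d(v,u):=(v_1-u_1)_++(u_2-v_2)_+\qquad\text{for all }u,v.
\end{equation}
Maxima and minima of height functions are height functions. Data $h_0$ which satisfy \eqref{lip} on a set of faces $A$ have largest and smallest extensions
\[
h_+(u)=\min_{v\in A}\big(h_0(v)+d(v,u)\big),\qquad h_-(u)=\max_{v\in A}\big(h_0(v)-d(u,v)\big).
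\]
Call a Lipschitz function $H$ on a convex polygon \emph{admissible} if $\nabla H\in[0,1]^2$ almost everywhere. In that case $\lfloor LH(\cdot/L)\rfloor$ is a height function. We say that $h$ is \emph{$\eta$-close} to $H$ if $|h-LH(\cdot/L)|\le\eta L$.

\begin{lm}\label{lm:patch}
Let $p\in[\delta,1-\delta]^2$. Let $h_0$ be a height function on an $n\times n$ box, within $2\eta n$ of an affine function of slope $p$. The height functions which agree with $h_0$ on the boundary of the box have total weight at least $e^{-Cn(\eta n+1)/\delta}Z_n(p;\eta)$.
\end{lm}

\begin{proof}
Shift each $h$ counted by $Z_n(p;\eta)$ so that it lies within $\eta n+1$ of the same affine function $\lambda$. Replace it by $(h\vee h_-)\wedge h_+$, where $h_\pm$ extend the boundary values of $h_0$. We have
\[
d(v,u)-\lambda(u)+\lambda(v)\ge\delta|u-v|_1,
\]
so $h$ is unchanged at distance greater than $(3\eta n+1)/\delta$ from the boundary. Hence at most $Cn(\eta n+1)/\delta$ vertices change. All weights are positive, so this bounds both the change in the logarithm of the weight and the logarithm of the number of preimages.
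\end{proof}

\begin{lm}\label{lm:limit}
The function $\sigma$ is bounded and lower semicontinuous, and is unchanged if $\limsup$ is replaced by $\liminf$ in \eqref{sigma-def}. If $p$ lies on the boundary of $[0,1]^2$, every configuration counted by $Z_n(p;\eta)$ has weight $\exp(-n^2(\sigma(p)+O(\eta)))$ for large $n$.
\end{lm}

\begin{proof}
Boundedness is clear. Semicontinuity follows from $Z_n(p';\eta)\le Z_n(p;2\eta)$ for $|p'-p|_1\le\eta$.

Let $p$ be an interior slope. Tile an $n\times n$ box with boxes of a fixed size $n'$, and apply Lemma \ref{lm:patch} in each of them, with $h_0$ the integer part of an affine function of slope $p$. The resulting functions lie within $Cn'$ of that affine function. For every $\eta'>0$ and $n'\ge1/\eta$ we obtain
\[
\liminf_{n\to\infty}n^{-2}\log Z_n(p;\eta')\ge (n')^{-2}\log Z_{n'}(p;\eta)-C\eta/\delta .
\]
Take the upper limit in $n'$, and then let $\eta$ and $\eta'$ tend to $0$.

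If $p=(s,0)$, a configuration counted by $Z_n(p;\eta)$ has $O(\eta n^2)$ occupied horizontal edges. Its weight is therefore $(qb)^{sn^2}e^{O(\eta n^2)}$. It is determined by its horizontal edges and its lower boundary, so the number of such configurations lies between $1$ and $e^{o(1)n^2}$, where $o(1)\to0$ as $\eta\to0$. The other three sides are treated in the same way.
\end{proof}

\subsection{Local estimates}

\begin{prop}\label{prop:local}
Let $H$ be admissible on a convex polygon $\mathcal P$, and consider height functions on $L\mathcal P$.
\begin{enumerate}
\item[(i)] If $Z$ is the total weight of those which are $\eta$-close to $H$, then
\[
\lim_{\eta\to0}\limsup_{L\to\infty}L^{-2}\log Z\le-\int_{\mathcal P}\sigma(\nabla H).
\]
\item[(ii)] Let $h_0=h_0^{(L)}$ be height functions which are $o(1)$-close to $H$, and let $\eta>0$. If $Z'$ is the total weight of those which are $\eta$-close to $H$ and agree with $h_0$ on the boundary, then
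\[
\liminf_{L\to\infty}L^{-2}\log Z'\ge-\int_{\mathcal P}\sigma(\nabla H).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\epsilon>0$. Almost every $u\in\mathcal P$ is a point of differentiability of $H$ and a Lebesgue point of $\sigma(\nabla H)$. For such $u$ let $p=\nabla H(u)$, and choose $\eta_u>0$ so small that
\[
\limsup_n n^{-2}\log Z_n(p;3\eta_u)\le-\sigma(p)+\epsilon.
\]
We also require that the error in Lemma \ref{lm:patch} (for interior $p$) or in Lemma \ref{lm:limit} (for boundary $p$) is at most $\epsilon n^2$ for large $n$.

On every sufficiently small square centred at $u$, the function $H$ differs from its tangent plane by at most $\eta_u$ times the side length, and the average of $\sigma(\nabla H)$ is within $\epsilon$ of $\sigma(p)$. By Vitali's covering theorem, finitely many disjoint squares of this kind, with sides at most $\epsilon$, cover $\mathcal P$ up to area $\epsilon$.

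For (i), take $\eta$ small. The restriction of $h$ to each square is then counted by the corresponding $Z_n(p;3\eta_u)$, and the remaining edges contribute a factor at most $e^{C\epsilon L^2}$.

For (ii), keep $h=h_0$ outside the squares, at a cost $e^{-C\epsilon L^2}$. Keep $h=h_0$ also in the squares of boundary slope, and use Lemma \ref{lm:limit} there. In the other squares use Lemmas \ref{lm:patch} and \ref{lm:limit}. The resulting functions lie within $C\epsilon L$ of $h_0$. Now let $\epsilon\to0$.
\end{proof}

\begin{cor}\label{cor:convex}
The function $\sigma$ is convex and continuous, and $\sigma(s,t)=\sigma(t,s)-(s-t)\log q$.
\end{cor}

\begin{proof}
An affine function of slope $\alpha p_1+(1-\alpha)p_2$ is a uniform limit of functions whose slope alternates between $p_1$ and $p_2$ on parallel strips, in proportions $\alpha$ and $1-\alpha$. Convexity follows from Proposition \ref{prop:local}(ii). A bounded, lower semicontinuous convex function on a polygon is continuous \cite[Theorem 10.2]{Rock}.

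Transposition exchanges the weights $qb$ and $b$, and exchanges the two turning vertices. The turning vertices alternate along each row, so their numbers differ by $O(n)$. At slope $(s,t)$, the number of vertices of weight $qb$ exceeds the number of weight $b$ by $(s-t)n^2+O(\eta n^2)$. This gives the last claim.
\end{proof}

\begin{prop}\label{prop:cyl}
For $\gamma\in\mathbb R$ and $k/N\to\rho\in(0,1)$,
\[
N^{-1}\log\Lambda(z)\longrightarrow\Phi(\rho,\gamma):=\max_{0\le t\le1}\big(\gamma t-\sigma(\rho,t)\big).
\]
\end{prop}

\begin{proof}
The number $\Lambda^N$ is at most the sum of the entries of $T^N$, which is a partition function on an $N\times N$ cylinder. Limits of the rescaled height functions, normalized at a corner, lie in the compact set of admissible $H$ with $H(1,u_2)=H(0,u_2)-\rho$. The average slope of such an $H$ is $(\rho,t)$ for some $t$, and the number of occupied horizontal edges is then $(t+o(1))N^2$. A finite cover, Proposition \ref{prop:local}(i) and Jensen's inequality give the upper bound.

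Conversely, $\Lambda^N$ is at least any diagonal entry of $T^N$. Apply Proposition \ref{prop:local}(ii) with $h_0$ the integer part of a linear function of slope $(k/N,j/N)$, where $j/N\to t$. This $h_0$ defines a doubly periodic configuration, and every configuration with its boundary values has $jN$ occupied horizontal edges.
\end{proof}

\subsection{The model in half-space}\label{sec:half}

\begin{proof}[Proof of Theorem \ref{thm:half}]
Configurations correspond to height functions on the faces below the diagonal which vanish on the bottom side. The values along the diagonal are unconstrained, since all four boundary vertices are allowed, and the boundary vertices contribute a factor $e^{O(L)}$. By stochasticity, the probability of a configuration in $L\mathcal D$ is its weight.

Proposition \ref{prop:local} holds with $\mathcal I$ on the right side, because the squares in its proof can be chosen to avoid the line $u_1=1$. Take $h_0=\lfloor LH(\cdot/L)\rfloor$ in part (ii). The set $\mathcal H$ is compact, and $\mathcal I$ is lower semicontinuous since $\sigma$ is convex and continuous. The large deviation principle follows.

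To compute $G_\nu$ we also prescribe the values $\#\{i:\nu_i>j\}$ along the top side, and $0$ along the right side. The upper bound follows again from compactness and part (i). The prescribed values satisfy \eqref{lip}, because $\nu$ has at most $L$ parts; let $h_\pm$ be their extreme extensions. For any $H$ in the minimization problem, the function
\[
h_0=\big(\lfloor LH(\cdot/L)\rfloor\vee h_-\big)\wedge h_+
\]
takes the prescribed values exactly and is $o(1)$-close to $H$. Part (ii) gives the lower bound.
\end{proof}

\section{Transfer matrix and Wronskian relation}

Let $0<k<N$. Conjugation by a diagonal matrix moves all the factors $e^\gamma$ onto one horizontal edge, where they become a twist $\xi=e^{N\gamma}$. We use this form of $T(z)$ in the present section.

The matrices $T(z)$ commute, by the Yang--Baxter equation, and are non-negative and irreducible for $z\in(0,1)$. They therefore share their Perron--Frobenius eigenvector. It follows that
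\[
\mathcal T(y)=(1-qy)^N\Lambda(y)
\]
is a polynomial of degree at most $N$, whose coefficients are real-analytic in $\xi>0$.

For $Q(y)=\prod_{j=1}^k(y-y_j)$ write $Q_q(y)=\prod_{j=1}^k(y-qy_j)$. We use the Bethe ansatz in the following standard form; see \cite[Chapter VII]{KBI}, and \cite{Bor} for the wave function. Suppose that the $y_j$ are distinct, avoid $0,1,q^{-1}$, and satisfy $y_i\ne qy_j$. Suppose also that $Q$ divides $(1-qy)^NQ_q(y)+\xi(1-y)^NQ(qy)$. Then the vector with components
\begin{equation}\label{bethe}
\sum_{\pi\in S_k}\prod_{i<j}\frac{y_{\pi(j)}-qy_{\pi(i)}}{y_{\pi(j)}-y_{\pi(i)}}\prod_{i=1}^k b(y_{\pi(i)})^{\nu_i-1},\qquad N\ge\nu_1>\dots>\nu_k\ge1,
\end{equation}
if non-zero, is a left eigenvector of $T(z)$ with eigenvalue $\big(Q_q(z)+\xi b(z)^NQ(qz)\big)/Q(z)$.

\begin{prop}\label{prop:wr}
For $\xi\ge1$ there are a real number $W$, a monic real polynomial $Q$ of degree $k$, and a real polynomial $P$ of degree at most $N-k$ with $P(0)=1$, all analytic in $\xi$, such that
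\begin{align}
\xi Q(y)P(y)-Q_q(y)P(qy)&=W(1-y)^N,\label{wr}\\
\mathcal T(y)Q(y)&=(1-qy)^NQ_q(y)+\xi(1-y)^NQ(qy),\label{tq}\\
\mathcal T(y)P(qy)&=\xi(1-qy)^NP(y)+q^k(1-y)^NP(q^2y).\label{tp}
\end{align}
At $\xi=1$ we have $Q=y^k$ and $P=1$. For $\xi>1$ we have $(-1)^kW>0$ and $\deg P=N-k$.
\end{prop}

\begin{proof}
Equation \eqref{wr} consists of $N+1$ equations for $N+1$ unknowns, and is solved by $Q=y^k$, $P=1$, $W=0$ at $\xi=1$. Its linearization there is
\[
\big(\delta Q-(\delta Q)_q\big)+y^k\big(\delta P(y)-\delta P(qy)\big)+y^k\delta\xi=(1-y)^N\delta W,
\]
where $(\delta Q)_q(y)=q^k\delta Q(y/q)$. The coefficient of $y^k$ gives $\delta W=(-1)^k\binom Nk^{-1}\delta\xi$. The other coefficients then determine $\delta Q$ and $\delta P$. Hence \eqref{wr} has an analytic solution near $\xi=1$.

For $\xi\neq1$ close to $1$, equation \eqref{wr} at $y$ and at $qy$ shows that \eqref{tq} and \eqref{tp} hold with $\mathcal T$ replaced by the polynomial
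\begin{equation}\label{cand}
W^{-1}\big(\xi^2Q(qy)P(y)-q^kQ_q(y)P(q^2y)\big).
\end{equation}
Moreover $Q(0)=W/(\xi-q^k)$ has exact order $\xi-1$, and the other non-leading coefficients of $Q$ are $O(\xi-1)$. The zeros of $Q$ are therefore asymptotic to the $k$ distinct $k$-th roots of $-Q(0)$, and the Bethe ansatz applies.

Each component of \eqref{bethe} is a symmetric function of the $y_j$ which is regular at the origin, with value $\prod_{j=1}^k(1-q^j)/(1-q)$ there. So the Bethe vector is real and positive for $\xi$ near $1$. It is thus the Perron--Frobenius eigenvector, and \eqref{cand} equals $\mathcal T$.

By analyticity, for all $\xi$ the constant term of $\mathcal T$ is $\xi+q^k$, and its coefficient of $y^N$ is $(-1)^N(q^N+\xi q^k)$. Equation \eqref{tp} now determines the Taylor coefficients of $P$ recursively from those of $\mathcal T$. The $n$-th step divides by $(1-q^n)(\xi-q^{k+n})$. Similarly, \eqref{tq} determines the coefficients of $Q$ from the top down, dividing by $(1-q^n)(q^N-\xi q^{k-n})$ for $1\le n\le k$. None of these factors vanishes for $\xi\ge1$. Hence $Q$, $P$ and $W=Q(0)(\xi-q^k)$ continue analytically to all $\xi\ge1$. The three identities and the bound on $\deg P$ persist.

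If $W=0$, the leading coefficients in \eqref{wr} give $\xi=q^{\deg P}\le1$. Thus for $\xi>1$ the number $W$ is non-zero and keeps its initial sign, and $\deg P=N-k$.
\end{proof}

In particular $\Lambda(z)=1+q^kb(z)^N$ at $\gamma=0$, so that
\begin{equation}\label{phi0}
\Phi(\rho,0)=0 .
\end{equation}
From now on $\gamma>0$, and $\delta N\le k\le(1-\delta)N$ for a fixed $\delta\in(0,1/2)$. We next show that the first term in \eqref{tp} dominates.

\begin{prop}\label{prop:dom}
For $N$ large and all $z\in(0,1)$ we have $P(z)>0$, and $\Lambda_1(z):=\xi P(z)/P(qz)$ lies between $\frac12\Lambda(z)$ and $\Lambda(z)$.
\end{prop}

\begin{proof}
By \eqref{tp}, the ratio $\chi=\Lambda_1/\Lambda$ satisfies
\[
\chi(z)=1-\frac{\omega(z)}{\chi(qz)},\qquad\omega(z)=\frac{\xi q^kb(z)^N}{\Lambda(z)\Lambda(qz)} .
\]
Two rows contribute to the diagonal of $T(z)$: the one with all horizontal edges empty, and the one with all of them occupied. Hence $\Lambda(z)\ge q^kb(z)^k$ and $\Lambda(z)\ge\xi b(z)^{N-k}$, which gives
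\[
\omega(z)\le\min\Big\{q^kb(qz)^{-N},\ \big(b(z)/b(qz)\big)^{N-k}\Big\}.
\]
The first bound is exponentially small for $z$ near $0$, and the second is exponentially small elsewhere. So $\omega\le1/4$ on $(0,1)$ for large $N$.

Near $z=0$ we have $P>0$ and $1/2<\chi\le1$, because $\chi(0)=\xi/(\xi+q^k)$. The recursion carries the conditions $P>0$ and $1/2\le\chi\le1$ from $(0,qz]$ to $(0,z]$.
\end{proof}

\section{Dressed functions}

\subsection{Identities and positivity}

We also write $X$ for convolution with $X(\vp)$ on the whole circle, with respect to $\dd\vp/2\pi$. Let $\Pi$ be convolution with the Poisson kernel $\sum_{n\in\mathbb Z}q^{|n|}e^{\ii n\vp}$. If $\bar g$ denotes the mean of $g$, then
\begin{equation}\label{PX}
(1-\Pi)Xg=\Pi g-\bar g .
\end{equation}
The Poisson kernel is positive, even, and decreasing on $[0,\pi]$. Therefore $\Pi$ preserves the class of odd functions which are non-negative on $(0,\pi)$. It also preserves the class of even functions which are non-increasing on $[0,\pi]$.

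Put $r_*=\min(r,1/r)$ and $\ell=\log|1+w|$, and let
\[
\ell_0=(1-\Pi)\ell=\log|1+r_*e^{\ii\vp}|-\log|1+qr_*e^{\ii\vp}|.
\]
With $\kappa=(1-q)^2/16$, we have for $0<\vp<\pi$
\begin{equation}\label{D0}
D_0:=-\ell_0'=\frac{(1-q)(1-qr_*^2)\,r_*\sin\vp}{|1+r_*e^{\ii\vp}|^2\,|1+qr_*e^{\ii\vp}|^2}\ \ge\ \kappa r_*\sin\vp .
\end{equation}
Write $I=(-\theta,\theta)$ and $\zeta=\log r+\ii\theta$.

\begin{lm}
For smooth $S$ and $T$,
\begin{equation}\label{parts}
\br{S',T}+\br{S,T'}=\frac1{2\pi}\Big[S^\dr T^\dr\Big]_{-\theta}^{\theta}.
\end{equation}
If $S$ and $T$ are analytic functions of $\log w$ which are real on the real axis, then
\begin{equation}\label{diff}
\dd\br{S,T}=\frac1\pi\im\big(S^\dr(\theta)T^\dr(\theta)\,\dd\zeta\big).
\end{equation}
\end{lm}

\begin{proof}
Differentiate \eqref{dress} in $\vp$ and integrate by parts. This shows that $(S^\dr)'$ is the dressing of
\begin{equation}\label{deriv}
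S'(\vp)+\frac1{2\pi}\big(X(\vp-\theta)S^\dr(\theta)-X(\vp+\theta)S^\dr(-\theta)\big).
\end{equation}
Integrate against $T$, and use $\br{X(\cdot\mp\theta),T}=T(\pm\theta)-T^\dr(\pm\theta)$. The result is \eqref{parts}.

Differentiating \eqref{dress} in $\theta$ gives, in the same way,
\[
2\pi\,\partial_\theta\br{S,T}=S^\dr(\theta)T^\dr(\theta)+S^\dr(-\theta)T^\dr(-\theta).
\]
For the functions in \eqref{diff} we have $\partial_{\log r}S=-\ii S'$ and $S^\dr(-\theta)=\overline{S^\dr(\theta)}$. So \eqref{diff} follows from the last display and \eqref{parts}.
\end{proof}

\begin{lm}\label{lm:pos}
We have $1^\dr>0$ on $[-\theta,\theta]$, and $(\im m)^\dr\ge D_0$ on $(0,\theta]$.
\end{lm}

\begin{proof}
Extend $U=1^\dr$ to the circle by $U=1-X(U\mathbf 1_I)$. By \eqref{PX},
\[
U=\br{1,1}+\Pi(U\mathbf 1_{I^c}).
\]
Here $\br{1,1}>0$, and $g\mapsto\Pi(g\mathbf 1_{I^c})$ is a positive operator of norm less than $1$ on $L^\infty$. The Neumann series gives $U>0$.

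For $r\ne1$, extend $D=(\im m)^\dr$ in the same way. Since $\im m=-\ell'$, we find $D=D_0+\Pi(D\mathbf 1_{I^c})$. Every term of the Neumann series is odd and non-negative on $(0,\pi)$, so $D\ge D_0$ there. The case $r=1$ follows by continuity.
\end{proof}

Consequently $R$ is the average of $\re m=\frac12+\frac{r^2-1}{2|1+w|^2}$ against a probability measure on $I$. This gives the first two of the following bounds, and Lemma \ref{lm:pos} gives the third:
\begin{equation}\label{bounds}
R\le\frac r{1+r}\ \ (r\le1),\qquad R\ge\frac r{1+r}\ \ (r\ge1),\qquad\Gamma\ge\frac1\pi\int_0^\theta\vp D_0\,\dd\vp .
\end{equation}

\subsection{A change of variables}

Write $\tilde R=R(r/z,\theta)$, $\tilde\Gamma=\Gamma(r/z,\theta)$ and $\Psi=-\br{m-R,\log(z+w)}$. All of these functions are real-analytic on $(0,\infty)\times(0,\pi)$.

\begin{prop}\label{prop:param}
\hfill
\begin{enumerate}
\item[(i)] $\dd\Psi=\tilde R\,\dd\Gamma+\tilde\Gamma\,\dd R$.
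\item[(ii)] $(R,\Gamma)$ is an analytic diffeomorphism from $(0,\infty)\times(0,\pi)$ onto $(0,1)\times(0,\infty)$.
\item[(iii)] If $R=\rho$ is fixed and $\Gamma\to0$, then $\tilde R\to J(\rho)$.
\item[(iv)] $\tilde\Gamma$ is not constant on any arc of a level curve of $\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U=1^\dr(\theta)$, $\Theta=\vp^\dr(\theta)$ and $E=(m-R)^\dr(\theta)$. By \eqref{parts} we have $\br{1,1}=U\Theta/\pi$, so $\Theta>0$. By Lemma \ref{lm:pos} we have $\im E>0$. Apply \eqref{diff} to the relations $\br{m-R,1}=0$ and $\Gamma=-\br{m-R,\log w}$, using $(\log w)^\dr(\theta)=U\log r+\ii\Theta$. We obtain
\begin{equation}\label{jac}
E\,\dd\zeta=-\frac\pi\Theta\,\dd\Gamma+\ii\Theta\,\dd R .
\end{equation}

(i) Let $S=\log(z+w)$. By \eqref{diff} and \eqref{jac},
\[
\dd\Psi=\frac{\im S^\dr(\theta)}{\Theta}\,\dd\Gamma+\Big(\br{1,S}-\frac\Theta\pi\re S^\dr(\theta)\Big)\dd R .
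\]
Now $S'=\ii w/(z+w)$, which is $\ii m$ with $r$ replaced by $r/z$. Equation \eqref{parts} with $T=1$ identifies the first coefficient as $\tilde R$. With $T=\vp$ it identifies the second as $\tilde\Gamma$.

(ii) By \eqref{jac} the map is a local diffeomorphism, and $\partial_\theta\Gamma=\Theta\im E/\pi>0$. For $r\neq1$ the functions $R$ and $\Gamma$ extend continuously to $\theta=\pi$, where \eqref{dress} is a convolution equation on the circle. There $1^\dr=1$ and $(\im m)^\dr=D_0$, so
\begin{equation}\label{ends}
R(r,\pi)=\mathbf 1_{r>1},\qquad\Gamma(r,\pi)=-\ell_0(\pi)=\log\frac{1-qr_*}{1-r_*}.
\end{equation}
Also $\Gamma\to0$ as $\theta\to0$, and by \eqref{bounds} we have $\Gamma\to\infty$ as $(r,\theta)\to(1,\pi)$.

Hence the level set $\Gamma=\gamma$ is the graph of a function $\theta(r)$ on an interval $(r_1,1/r_1)$, where $r_1<1$ and $\Gamma(r_1,\pi)=\gamma$. At both ends $\theta(r)\to\pi$. Along this graph, \eqref{jac} gives $\dd\log r=\Theta\im E\,|E|^{-2}\dd R$. So $R$ increases strictly, from $0$ to $1$.

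(iii) By \eqref{bounds}, $r$ lies between $1$ and $\rho/(1-\rho)$, and then $\Gamma\ge c\,\theta^3$. Thus $\theta\to0$. It follows that $r/(1+r)\to\rho$ and $\tilde R-r/(r+z)\to0$.

(iv) Otherwise $\tilde\Gamma$ would be constant on the whole level curve, by analyticity. Its limits at the two ends are $\Gamma(r_1/z,\pi)$, interpreted as $\infty$ if $r_1=z$, and $\Gamma(1/(r_1z),\pi)$. These differ, by \eqref{ends}, because $\min(r_1/z,z/r_1)>r_1z$.
\end{proof}

\section{Separation of the Bethe roots}

\subsection{A nonlinear integral equation}

Let $y_j$ and $p_j$ be the zeros of $Q$ and $P$, and put $r_-=\max|y_j|$ and $r_+=\min|p_j|$. These depend continuously on $\gamma>0$. As $\gamma\to0$ we have $r_-\to0$ and $r_+\to\infty$.

Suppose that $r_-\le r_+$, and let $r$ be the point of $[r_-,r_+]$ closest to $1$. We parametrize the circle $|y|=r$ by $y=-w=-re^{\ii\vp}$. In this section $\rho=k/N$. For $|\vp|<\pi$ define
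\begin{align*}
NG&=\log\xi+\sum_j\Big(\Log\big(1+\tfrac{y_j}w\big)-\Log\big(1+\tfrac{qy_j}w\big)\Big)+\sum_j\Big(\Log\big(1+\tfrac w{p_j}\big)-\Log\big(1+\tfrac{qw}{p_j}\big)\Big),\\
N\eps&=\log|W|+N\Log(1+w)-k\Log w-\sum_j\Log\big(1+\tfrac{qy_j}w\big)-\sum_j\Log\big(1+\tfrac{qw}{p_j}\big).
\end{align*}
Both functions are conjugated by $\vp\mapsto-\vp$. The function $\eps$ is analytic for $|\vp|<\pi$. The function $G$ is periodic, with logarithmic singularities at any zeros of $QP$ on the circle.

Since $(-1)^kW>0$, the Wronskian relation \eqref{wr} reads
\begin{equation}\label{exp}
e^{NG}=\frac{\xi Q(y)P(y)}{Q_q(y)P(qy)}=1+e^{N\eps}.
\end{equation}
The denominator does not vanish on the circle. So the zeros of $QP$ on the circle are exactly those of $1+e^{N\eps}$, with the same multiplicities. Expanding the logarithms in Fourier series gives
\begin{equation}\label{nlie}
\eps=\Log(1+w)-\ii\rho\vp+\beta-XG,\qquad\bar G=\gamma,
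\end{equation}
for a real constant $\beta$. The $n$-th Fourier coefficient of $XG$ is at most $q^{|n|}/|n|$ in modulus.

Let $f=\re\eps$. The function $f-\ell_0$ is smooth, even and periodic, and
\[
\mu=\inf_{0<\vp<\pi}\frac{-(f-\ell_0)'(\vp)}{\sin\vp}
\]
depends continuously on $\gamma$ as long as $r_-\le r_+$.

\subsection{A self-improving estimate}

\begin{lm}\label{lm:boot}
Let $N\ge N_0(q,\delta)$, and suppose that
\begin{equation}\label{hyp}
r_-\le r_+,\qquad r_*\ge\delta/2,\qquad\mu\ge-\kappa r_*/2 .
\end{equation}
Then all three inequalities are strict. Moreover $-f'\ge c\sin\vp$ on $(0,\pi)$, and $\{f>0\}=I=(-\theta,\theta)$ for some $\theta\in[0,\pi)$. Finally,
\begin{equation}\label{err}
\|G-\eps\mathbf 1_I\|_{L^1}\le CN^{-3/2},\qquad\text{and}\qquad|\eps(\theta)|\le\pi/N\ \text{ if }\theta>0.
\end{equation}
The constants depend only on $q$ and $\delta$.
\end{lm}

\begin{proof}
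\emph{Step 1: the real part.} By \eqref{D0} and \eqref{hyp}, $-f'\ge(\kappa\delta/4)\sin\vp$ on $(0,\pi)$. Hence the set $\{|f|\le u\}$ has measure at most $C\sqrt u$, and
\begin{equation}\label{int}
\frac1N\int_{-\pi}^{\pi}-\log\big(1-e^{-N|f|}\big)\,\dd\vp\le CN^{-3/2}\int_0^\infty\frac{\sqrt u}{e^u-1}\,\dd u .
\end{equation}
Let $e_0=\re G-\max(f,0)$. By \eqref{exp}, $|e_0|\le-N^{-1}\log(1-e^{-N|f|})$, so $\|e_0\|_{L^1}\le CN^{-3/2}$.

Apply $1-\Pi$ to the real part of \eqref{nlie}, and use \eqref{PX}. This gives
\[
f-\ell_0=\Pi\big(\min(f,0)\big)-\Pi e_0+\gamma .
\]
The first term on the right is non-increasing on $[0,\pi]$. The second is even and periodic, so its derivative is bounded by $C\|e_0\|_{L^1}\sin\vp$. Thus $\mu\ge-CN^{-3/2}$, and the third inequality in \eqref{hyp} is strict.

\emph{Step 2: branches.} Define $\theta\in[0,\pi]$ by $\{f>0\}\cap(-\pi,\pi)=(-\theta,\theta)$. Zeros of $QP$ on the circle can occur only where $f=0$. There is none at $\vp=0$, because $\eps(0)$ is real. We claim that
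\begin{equation}\label{branch}
NG=N\eps+\Log(1+e^{-N\eps})\ \text{ on }[0,\theta),\qquad NG=\Log(1+e^{N\eps})\ \text{ on }(\theta,\pi].
\end{equation}
Indeed, in each equation the two sides are continuous and have the same exponential. They are real at $\vp=0$ in the first case, and at $\vp=\pi$ in the second. Together with \eqref{int}, this proves the first bound in \eqref{err}.

Suppose that $\theta=\pi$. Then $r\ne1$, and \eqref{nlie} shows that $N\im\eps(\pi^-)$ equals $-k\pi$ or $(N-k)\pi$. A zero of $QP$ at $\vp=\pi$ has multiplicity at most two, since $f''(\pi)>0$. Each zero there contributes $\pm\pi/2$ to $N\im G(\pi^-)$, and the other zeros contribute nothing in total. So \eqref{branch} gives $|N\im\eps(\pi^-)|\le3\pi/2$, a contradiction. Therefore $\theta<\pi$.

\emph{Step 3: zeros on the circle.} If $\theta=0$, there are no zeros on the circle. Then $r_-<r=1<r_+$, and the proof is complete.

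Let $\theta>0$. Any zeros on the circle lie at $\vp=\pm\theta$, and they are simple because $f'(\theta)\neq0$. So $Q$ and $P$ cannot both vanish on the circle, and $r_-<r_+$.

By the definition of $G$, the function $N\im G$ jumps at $\theta$ by $-\pi$ if $P$ vanishes there, by $+\pi$ if $Q$ does, and by $0$ otherwise. By \eqref{branch}, the same jump equals
\[
\Arg(1+e^{N\eps})\big|_{\theta^+}-\Arg(1+e^{-N\eps})\big|_{\theta^-}-N\im\eps(\theta).
\]
The two arguments lie in $[-\pi/2,\pi/2]$. If there is a zero at $\theta$, both equal $\Arg(-\eps'(\theta))$. In all cases we obtain $|N\im\eps(\theta)|\le\pi$, which is the second bound in \eqref{err}. We also obtain
\begin{equation}\label{sign}
N\im\eps(\theta)=\pi\ \text{ if }r=r_+,\qquad N\im\eps(\theta)=-\pi\ \text{ if }r=r_- .
\end{equation}

\emph{Step 4: the radius.} By \eqref{nlie}, the restriction of $\im\eps$ to $I$ is the dressing of
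\[
S=\Arg(1+w)-\rho\vp-X\im(G-\eps\mathbf 1_I).
\]
By \eqref{err}, $S'=\re m-\rho+O(N^{-3/2})$ uniformly on $I$. Since $1^\dr>0$, equation \eqref{parts} with $T=1$ gives
\[
\frac1\pi\,1^\dr(\theta)\im\eps(\theta)=\br{1,1}\big(R(r,\theta)-\rho+O(N^{-3/2})\big).
\]
If $r<1$, then $r=r_+$, and \eqref{sign} and \eqref{bounds} give $\rho\le r/(1+r)+O(N^{-3/2})$. If $r>1$, then $r=r_-$, and in the same way $1-\rho\le1/(1+r)+O(N^{-3/2})$. In both cases $r_*\ge\delta-O(N^{-3/2})>\delta/2$.
\end{proof}

\begin{thm}\label{thm:sep}
Let $N\ge N_0(q,\delta)$ and $\delta N\le k\le(1-\delta)N$. For every $\gamma>0$, each zero of $Q$ has smaller modulus than each zero of $P$, and the conclusions of Lemma \ref{lm:boot} hold.
\end{thm}

\begin{proof}
The set of $\gamma>0$ which satisfy \eqref{hyp} is closed by continuity, and open by Lemma \ref{lm:boot}. It remains to show that it is non-empty. For small $\gamma$ we have $r_-<1<r_+$, so $r=1$. As $\gamma\to0$, the function $XG$ tends to $0$ together with its derivatives. Hence $-(f-\ell_0)'/\sin\vp$ tends uniformly to $-(\Pi\ell)'/\sin\vp=q|1+qe^{\ii\vp}|^{-2}>0$. So \eqref{hyp} holds for small $\gamma$.
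\end{proof}

\section{Explicit formula for the surface tension}

\subsection{The free energy}\label{sec:free}

\begin{proof}[Proof of Theorem \ref{thm:free}]
The first claim is Proposition \ref{prop:param}(ii). Fix $\gamma>0$ and let $k/N\to\rho$. We add a subscript $N$ to the objects of the previous section.

\emph{Step 1: the limiting equation.} By \eqref{err}, the mean of $\max(f_N,0)$ is $\gamma+o(1)$. It follows that $\theta_N>0$ for large $N$, and that $\beta_N$ is bounded. Pass to a subsequence along which $r_N$, $\beta_N$ and $XG_N$ converge, the last in $C^\infty$. Then $r_N\to r\in(0,\infty)$, and $\eps_N\to\eps$ locally uniformly on $(-\pi,\pi)$. The function $\re\eps$ is strictly decreasing on $(0,\pi)$. So $\theta_N\to\theta$, where $\{\re\eps>0\}=(-\theta,\theta)$, and $\theta>0$ because $\gamma>0$.

We also have $\theta<\pi$. If $r=1$, this holds because $\re\eps\to-\infty$ at $\pi$. If $r\ne1$, the convergence is uniform on $[-\pi,\pi]$. Then \eqref{err} gives $\eps(\theta)=0$, while $\im\eps(\pi)$ equals $-\rho\pi$ or $(1-\rho)\pi$.

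By \eqref{err} and \eqref{nlie}, $G_N\to\eps\mathbf 1_I$ in $L^1$, and
\[
\eps=\big(\Log(1+w)-\ii\rho\vp+\beta\big)^\dr\ \text{ on }I,\qquad\eps(\pm\theta)=0,\qquad\int_I\eps\,\frac{\dd\vp}{2\pi}=\gamma .
\]
The boundary terms in \eqref{deriv} vanish, so $\eps'=\ii(m-\rho)^\dr$. Integration by parts gives, for smooth $T$,
\begin{equation}\label{test}
\int_I\eps\,T'\,\frac{\dd\vp}{2\pi}=-\ii\br{m-\rho,T}.
\end{equation}
The choices $T=1$ and $T=\vp$ yield $R(r,\theta)=\rho$ and $\Gamma(r,\theta)=\gamma$. By Proposition \ref{prop:param}(ii), the limit $(r,\theta)$ does not depend on the subsequence. Hence the whole sequence converges.

\emph{Step 2: the eigenvalue.} The Fourier series of $G_N$ gives
\begin{equation}\label{cauchy}
\int_{-\pi}^{\pi}G_N\,\frac w{w+z}\,\frac{\dd\vp}{2\pi}=
\begin{cases}
N^{-1}\log\Lambda_1(z),&0<z<r_N,\\
N^{-1}\log\big(Q_q(z)/Q(z)\big),&z>r_N.
\end{cases}
\end{equation}
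For $z\neq r$, the left side converges to $\Psi=-\br{m-\rho,\log(z+w)}$, by \eqref{test} with $T=\log(z+w)$. By Propositions \ref{prop:cyl} and \ref{prop:dom}, $N^{-1}\log\Lambda_1(z)\to\Phi(\rho,\gamma)$ for every $z\in(0,1)$. This proves $\Phi=\Psi$ when $z<r$.

Let $r<z<1$. For large $N$ we have $Q(z)>0$ and $P(qz)>0$. By \eqref{wr}, the difference
\[
\Lambda_1(z)-\frac{Q_q(z)}{Q(z)}=\frac{W(1-z)^N}{Q(z)P(qz)}
\]
therefore has the sign $(-1)^k$. A sequence with $k$ even gives $\Phi\ge\Psi$, and a sequence with $k$ odd gives $\Phi\le\Psi$. Neither limit depends on the sequence, so $\Phi=\Psi$.

Finally, both sides are continuous in $z\in(0,1)$. For $\Phi$, this holds because each of the $N$ weights in a row is a positive continuous function of $z$. This covers the case $z=r$.
\end{proof}

\subsection{The Legendre transform}\label{sec:sigma}

\begin{proof}[Proof of Theorem \ref{thm:sigma}]
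Convexity, continuity and part (iii) are Corollary \ref{cor:convex}. By Proposition \ref{prop:cyl} and convex duality,
\begin{equation}\label{dual}
\sigma(s,t)=\sup_{\gamma\in\mathbb R}\big(\gamma t-\Phi(s,\gamma)\big),\qquad0<s<1 .
\end{equation}
By Theorem \ref{thm:free} and Proposition \ref{prop:param}, $\Phi$ is analytic on $(0,1)\times(0,\infty)$, with $\partial_\gamma\Phi=\tilde R$ and $\partial_s\Phi=\tilde\Gamma$.

For fixed $s$, the derivative $\partial_\gamma\Phi$ is non-decreasing in $\gamma$. It tends to $J(s)<1$ as $\gamma\to0$. It tends to $1$ as $\gamma\to\infty$, because $\sigma$ is bounded. Being analytic and non-constant, it is strictly increasing. Therefore $(R,\tilde R)$ is a continuous bijection onto $\mathcal L$, and it is a homeomorphism by invariance of domain.

At $(s,t)=(R,\tilde R)$, the supremum in \eqref{dual} is attained only at $\gamma=\Gamma=-\br{m-s,\log w}$. This gives \eqref{sigma-formula}. The maximizer depends continuously on $(s,t)$, so $\sigma$ is continuously differentiable on $\mathcal L$, with $\partial_s\sigma=-\tilde\Gamma$ and $\partial_t\sigma=\Gamma$. If $\sigma$ were affine on a segment in $\mathcal L$, its gradient would be constant along that segment. This contradicts Proposition \ref{prop:param}(iv), and part (i) follows.

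By \eqref{phi0} and \eqref{dual}, $\sigma\ge0$. Letting $\gamma\to0$ in $\sigma=\gamma t-\Phi$ shows that $\sigma(s,J(s))=0$. The function $J$ is concave, with $J(0)=0$ and $J(1)=1$. So the convex hull of its graph is $\{s\le t\le J(s)\}$, and part (ii) follows from the convexity of $\sigma$.
\end{proof}

\section{ASEP on a ring}\label{sec:asep}

\begin{proof}[Proof of Theorem \ref{thm:asep}]
At $z=1$ we have $b=0$, and $T(1)$ is $e^{\gamma k}$ times the cyclic shift $\mathsf S$. To first order in $b$, one path makes an extra step with weight $be^\gamma$, or omits its step with weight $qbe^{-\gamma}$, subject to exclusion. Expanding the weights $1-b$ and $1-qb$ as well, we get
\[
T(z)=e^{\gamma k}\,\mathsf S\big(1+b\,\mathcal M_\gamma+O(b^2)\big).
\]
Here $\mathcal M_\gamma$ is the ASEP generator with right and left jumps weighted by $e^{\gamma}$ and $e^{-\gamma}$, and its leading eigenvalue is $E_N(\gamma)$. The Perron--Frobenius vector of $T(z)$ is invariant under $\mathsf S$. Hence
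\[
E_N(\gamma)=-(1-q)\,\partial_z\log\Lambda(z)\big|_{z=1}.
\]

By \eqref{tp} and Proposition \ref{prop:dom}, $\Lambda-\Lambda_1$ vanishes to order $N$ at $z=1$. If $r_N<1$, then by \eqref{tq} so does $\Lambda-Q_q/Q$. Differentiating \eqref{cauchy} therefore gives
\[
\frac{E_N(\gamma)}{N}=(1-q)\int_{-\pi}^\pi G_N\,\frac w{(1+w)^2}\,\frac{\dd\vp}{2\pi}.
\]
The point $w=-1$ causes no difficulty. Indeed $f_N\le\log|1+w|+C$, so \eqref{branch} gives $|G_N|\le(C|1+w|)^N$ wherever $|1+w|$ is small. Also $|w+z|\ge|1+w|/2$ for $|w|\ge1$ and $0<z\le1$. These bounds justify the differentiation when $r_N=1$. They also show that a small neighbourhood of $w=-1$ is negligible as $N\to\infty$.

Elsewhere we use the convergence $G_N\to\eps\mathbf 1_I$ in $L^1$. By \eqref{test} with $T=m$, the integral tends to $-\br{m-\rho,m}=-\br{m-\rho,m-\rho}$.
\end{proof}

\end{document}
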